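\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\diam}{\mathop{\mathrm{diam}}}

\begin{document}

\title{Scaling limits for weakly interacting quadrangulations\\ on the torus and in higher genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider random bipartite quadrangulations of genus $g\geq1$ whose law is perturbed by an arbitrary weak local interaction, such as a small finite-range potential or a spin system at high temperature. No exact solution or encoding by labelled trees is known for these models in general. We prove that, as the weight per face increases to its critical value, the quadrangulation rescaled by the fourth root of its size converges in the Gromov--Hausdorff sense to the Brownian surface of genus $g$. The main step is a coupling under which the interacting quadrangulation and a uniform one contain the same map of genus $g$, with faces of at most logarithmic degree. It is obtained by deleting edges at random, which performs a change of variables in the associated matrix model.
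\end{abstract}

\section{Introduction}

\subsection{Some definitions}

Unless stated otherwise, maps are bipartite, drawn on closed oriented surfaces, and rooted at an oriented edge. We write $|Q|$ for the number of faces of a quadrangulation $Q$ and $d_Q$ for its graph distance. ``With high probability'' (w.h.p.) means with probability tending to $1$.

A \emph{cell} $\cc$ is a connected bipartite oriented surface obtained from finitely many squares by gluing some pairs of sides. It has $|\cc|$ squares and $e(\cc)$ glued pairs. The cell with one square and no gluing is denoted by $\square$. If $D$ is a set of edges of $Q$, then gluing the faces of $Q$ along $D$ only gives the \emph{cells of $(Q,D)$}. An \emph{interaction of strength $\eta$} is a function $\omega$ on isomorphism classes of cells with $\omega(\square)=1$ and $0\leq\omega(\cc)\leq\eta^{e(\cc)}$. It gives $Q$ the weight
\[
Z_\omega(Q)=\sum_{D}\ \prod_{\cc\text{ cell of }(Q,D)}\omega(\cc).
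\]
This definition covers the two standard kinds of weak interaction.

\emph{Spin systems.} Give the faces independent spins $\sigma_f$ in any probability space, and let $J$ be a symmetric function with $0\leq J\leq\log(1+\eta)$. The partition function $\E\prod e^{J(\sigma_f,\sigma_{f'})}$, with one factor per edge, equals $Z_\omega(Q)$ for $\omega(\cc)=\E\prod(e^{J}-1)$, the product being over the glued pairs of $\cc$. This includes the Ising, Potts and $O(N)$ models at high temperature, with couplings of either sign and in any field.

\emph{Finite-range potentials.} Fix $r\geq1$. The \emph{window} of a face $f$ is the set of edges of the faces at dual distance less than $r$ from $f$. It has at most $N_r$ edges. Let $\Phi(Q,f)\in[0,\eps]$ depend only on the cell, pointed at $f$, obtained by gluing along this window. Expand $\prod_f(1+(e^{\Phi(Q,f)}-1))$, and let $D$ be the union of the windows of the chosen faces. We get $\exp\sum_f\Phi(Q,f)=Z_\omega(Q)$, where $\omega$ has strength $4(e^\eps-1)^{1/N_r}$ for small $\eps$. For instance, one may reward or penalize the occurrences of any finite list of patterns.

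The signs of $J$ and $\Phi$ are no restriction, since adding a constant only changes the weight per face.

\subsection{Random maps and universality}

Le Gall \cite{LG} and Miermont \cite{Mi} proved that uniform planar quadrangulations converge to the Brownian sphere. In positive genus, Bettinelli \cite{Be10} obtained subsequential limits for quadrangulations, and Beffara, Huynh and L\'ev\^eque \cite{BHL} did so for essentially simple triangulations of the torus. Uniform quadrangulations are now well understood, and we use the following results.

\begin{theorem}[\cite{BC,BM,Be12}]\label{th:known}
For $g\geq0$, the number of quadrangulations of genus $g$ with $n$ faces is asymptotic to a constant times $12^nn^{5(g-1)/2}$. For $g\geq1$, let $Q_n$ be uniform among them. With its uniform vertex measure, $(V(Q_n),(9/8n)^{1/4}d_{Q_n})$ converges in the Gromov--Hausdorff--Prokhorov sense to the Brownian surface $\mathbf S_g$. The limit is homeomorphic to the surface of genus $g$ and its measure has full support. The convergence is $1$-regular. In particular, the probability that $Q_n$ has a non-contractible cycle shorter than $sn^{1/4}$ tends to $0$ as $n\to\infty$ and then $s\to0$.
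\end{theorem}

The conjecture behind this line of work, stated in \cite{Be12} and \cite{BHL}, is that $\mathbf S_g$ is universal: it should be the limit of every reasonable model of genus $g$. The published instances of universality, even in the plane, concern exactly solvable families. They use a bijection with labelled trees \cite{LG,ABA}, a decomposition into blocks that relates the family to one with such a bijection \cite{St}, or a modification of distances in such a family \cite{CLG,Le}. A generic local perturbation has none of these structures. The Ising model on random maps is solvable \cite{Ka} and its local limit is known \cite{AMS}, but we know of no published scaling limit for it at high temperature.

\subsection{Main results}

We prove universality for all weak interactions, in every positive genus.

\begin{theorem}\label{th:main}
There is $\eta_0>0$ such that every interaction $\omega$ of strength $\eta_0$ has constants $t_c,b>0$ with the following property for all $g\geq1$. For $t<t_c$, let $Q_t$ be a quadrangulation of genus $g$ chosen with probability proportional to $t^{|Q|}Z_\omega(Q)$. Then, as $t\uparrow t_c$,
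\[
\Big((1-t/t_c)|Q_t|,\ \big(V(Q_t),|Q_t|^{-1/4}d_{Q_t}\big)\Big)\longrightarrow(\Gamma,\ b\,\mathbf S_g)
\]
in distribution, for the Gromov--Hausdorff topology on the second coordinate. Here $\Gamma$ is independent of $\mathbf S_g$ and has the Gamma law of shape $(5g-3)/2$. The same limit $b\,\mathbf S_g$ is obtained by taking $t=t_c$, restricting to $n\leq|Q|\leq\lambda n$ for any $\lambda>1$, and letting $n\to\infty$.
\end{theorem}

This follows from a stronger statement: the interacting quadrangulation is a uniform one whose small scales have been rewritten.

\begin{theorem}\label{th:coupling}
For $\omega$ as above there are $\kappa,c>0$ with the following property for all $g\geq1$ and $\lambda>1$. Choose $Q^1$ with weight $t_c^{|Q|}Z_\omega(Q)$ among the quadrangulations of genus $g$ with $n\leq|Q|\leq\lambda n$. Choose $Q^0$ with weight $12^{-|Q|}$ among those with $\kappa n\leq|Q|\leq\lambda\kappa n$. They can be coupled so that w.h.p.:
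\begin{enumerate}
\item $Q^0$ and $Q^1$ have a common submap $C$ of genus $g$, whose faces have degree $O(\log n)$, and $|Q^0|/|Q^1|=\kappa+o(1)$;
\item every vertex of $Q^0$ and of $Q^1$ is within distance $o(n^{1/4})$ of $C$;
\item $\max_{x,y\in V(C)}|d_{Q^1}(x,y)-c\,d_{Q^0}(x,y)|=o(n^{1/4})$.
\end{enumerate}
\end{theorem}

The coupling also shows that the counting constants of all genera are universal.

\begin{corollary}\label{cor:count}
For every $g\geq1$, with sums over quadrangulations of genus $g$,
\[
\sum_{|Q|\leq n}t_c^{|Q|}Z_\omega(Q)\ \sim\ \kappa^{5(g-1)/2}\sum_{|Q|\leq n}12^{-|Q|}.
\]
\end{corollary}

\begin{remark}
The size is random in these statements. Conditioning on an exact size would need local limit estimates that we do not prove. We also do not treat triangulations, nor genus $0$: the map $C$ is singled out by its genus.
\end{remark}

Several ingredients have precursors. Gluings of cells are the stuffed maps of Borot \cite{Bo}. That deleting edges preserves the class of Boltzmann maps is familiar from percolation \cite{BCM}. Transporting one equilibrium measure to another is the method of \cite{GS,Sh,BFG} for matrix models. Our point is that such a transport can be carried out on the maps themselves, with nonnegative probabilities. The comparison of distances by subadditivity along layers follows Curien and Le Gall \cite{CLG} and Leh\'ericy \cite{Le}, who work in the plane with Krikun's decomposition \cite{Kr}. We use exit lines of labelled trees instead, which are available in every genus.

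\subsection*{Structure of the paper}

Section~\ref{sec:dec} reduces the model to Boltzmann maps and locates its critical point. In Section~\ref{sec:thin} we delete edges in the uniform and interacting models until their face weights agree exactly. Section~\ref{sec:coupling} builds the coupling and proves items 1 and 2 of Theorem~\ref{th:coupling}. Section~\ref{sec:half} defines $c$ in a half-plane model, and Section~\ref{sec:proof} proves item 3 and Theorem~\ref{th:main}. The letter $K$ denotes constants that may change from line to line.

\section{Decomposition of dissected quadrangulations}\label{sec:dec}

\subsection{Components, discs and fillings}

A \emph{weighting of strength $\eta$} is a function $\omega$ on cells with $\omega(\square)\in[1/20,1]$ and $0\leq\omega(\cc)\leq\eta^{e(\cc)}$. A \emph{dissected quadrangulation} is a pair $(Q,D)$, with weight $\prod_\cc\omega(\cc)$. The edges of $D$ are called \emph{deleted}. The \emph{size} of any object made of squares is its number of squares.

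The unglued sides of a cell form cycles, its \emph{rims}. If their lengths are $2k_i$, then $\sum k_i\leq2|\cc|$. If $\cc\neq\square$, then $e(\cc)\geq|\cc|/2$. Capping the rims gives a map with at most $4|\cc|$ edges. So by \cite{BC} there are at most $C_hK_0^s$ cells of size $s$ and genus at most $h$ rooted at a side, with $K_0$ absolute. Hence for every $L$, if $\eta$ is small enough,
\begin{equation}\label{eq:small}
\sum_{\cc\neq\square\text{ rooted, of genus}\leq h}\omega(\cc)L^{|\cc|}<\infty\qquad\text{for all }h,
\end{equation}
and the sum for $h=0$ tends to $0$ with $\eta$.

The undeleted edges, with the cyclic orders inherited from $Q$, form a disjoint union of maps, the \emph{components}. Isolated vertices are discarded, as they are interior points of cells. The faces of the components correspond bijectively to the rims, and $Q$ is recovered by sewing the cells to the components. By Euler's formula, the genus of $Q$ is the sum of the genera of the cells and components, plus the cycle rank of their incidence graph.

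A \emph{disc} of perimeter $2k$ is a planar dissected quadrangulation with an additional root face of degree $2k$, which carries no weight and has no deleted edge. A \emph{filling} of perimeter $2k$ is a planar cell rooted on a rim of length $2k$, with a disc sewn into each other rim. Let $W_k$ and $q_k$ be the total weights of discs and of fillings of perimeter $2k$, and let $W_0=1$. Then
\begin{equation}\label{eq:q}
q_k=\sum_\cc\omega(\cc)\prod_iW_{k_i},
\end{equation}
where $\cc$ is planar and rooted on a rim of length $2k$, and its other rims have lengths $2k_i$.

If $Q$ has genus $g\geq1$ and one of its components has genus $g$, we call that component the \emph{skeleton}. A dissected quadrangulation with a skeleton is the same thing as a map of genus $g$ with a filling in each face.

\subsection{Boltzmann maps}

For a nonnegative sequence $q$, let $w_q(M)=\prod_fq_{\deg(f)/2}$. Let $W_k(q)$ be the total weight of planar maps with an unweighted root face of degree $2k$. Decomposing a disc along the component of its root gives $W_k=W_k(q)$ for the sequence \eqref{eq:q}. Put
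\[
u(r)=r-\sum_{k\geq1}\binom{2k-1}{k}q_kr^k.
\]
It is classical (see \cite{BDG,Cu}) that the $W_k(q)$ are finite if and only if $u$ takes the value $1$. In that case, if $R$ is the smallest positive solution of $u(R)=1$,
\begin{equation}\label{eq:W}
W_k(q)=\binom{2k}{k}\int_0^Rr^ku'(r)\,dr=k\binom{2k}{k}\int_0^Rr^{k-1}(1-u(r))\,dr.
\end{equation}
By concavity, $1-u(r)\geq3q_2(R-r)^2$. So if $q_2>0$,
\begin{equation}\label{eq:Wbounds}
K^{-1}k^{-5/2}(4R)^k\leq W_k(q)\leq(4R)^k,\qquad\frac{\partial W_k(q)}{\partial q_j}\leq(4R)^{k+j},
\end{equation}
the derivative being taken from below.

The first formula in \eqref{eq:W} says that $W_k(q)=\int y^{2k}\,d\mu(y)$, where $\mu$ is the mixture of the arcsine laws on $[-2\sqrt r,2\sqrt r]$ with respect to $u'(r)\,dr$. We call \emph{spectral measure} the symmetric compactly supported measure with even moments $W_k$.

\subsection{The critical point}

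The \emph{uniform model} is the weighting equal to $1/12$ on $\square$ and to $0$ elsewhere. For it, $u(r)=r-r^2/4$ and $R=2$.

\begin{lemma}\label{lem:crit}
Given $\eps,L>0$, every interaction $\omega$ of small enough strength has a $t_c\in[1/13,1/12]$ such that the weighting $t_c^{|\cc|}\omega(\cc)$ satisfies:
\begin{enumerate}
\item[(a)] $W_k\leq9^k$, and the sum of weight times size over discs of perimeter $2k$ is $O(10^k)$;
\item[(b)] $u'(R)=0$, and $|u(r)-r+r^2/4|\leq\eps$ for complex $|r|\leq L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the set of sequences with $0\leq W_k\leq9^k$, with the norm $\sup|W_k|/10^k$. For $t\in[1/13,1/12]$ and $W\in\mathcal W$, formula \eqref{eq:q} for the weighting $t^{|\cc|}\omega(\cc)$ defines a sequence $q(t,W)$ and a function $u_{t,W}$. The cell $\square$ contributes $-3tr^2$ to $u_{t,W}$. By \eqref{eq:small}, on any given complex disc, the contribution of the other cells is small and has a small Lipschitz constant in $(t,W)$. Put
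\[
\Psi_t(W)_k=k\binom{2k}{k}\int_0^{9/4}r^{k-1}\Big(1-\max_{[0,r]}u_{t,W}\Big)_+dr.
\]
Then $\Psi_t$ is a contraction of $\mathcal W$. It is Lipschitz in $t$ and nondecreasing in $(t,W)$. So its fixed point $W(t)$ is nondecreasing and Lipschitz in $t$.

The maximum of $u_{t,W(t)}$ on $[0,9/4]$ exceeds $1$ for $t=1/13$ and is at most $1$ for $t=1/12$. It therefore equals $1$ at some $t_c$. As the strength tends to $0$, we have $t_c\to1/12$, and the maximum is attained near $2$.

For $t\leq t_c$ and $W\leq W(t)$, formula \eqref{eq:W} gives $\Psi_t(W)=W(q(t,W))$. So the iterates of $\Psi_t$ started from $0$ are the weights of discs in which discs are nested to a bounded depth. Hence $W(t)$ is the true sequence of disc weights. This proves (b), and (a) follows by differentiating in $t$.
\end{proof}

We call the weighting $t_c^{|\cc|}\omega(\cc)$ the \emph{interacting model}.

\section{Edge deletion as a change of variables}\label{sec:thin}

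\subsection{Thinning}

Let $(p_k)$ be nonnegative numbers with $2kp_k\leq1$. To \emph{thin} a dissected quadrangulation, let each face of each component independently pick at most one of its sides. A face of degree $2k$ picks each side with probability $p_k$. Then add the picked edges to $D$.

\begin{lemma}\label{lem:thin}
Let $\omega$ have strength $\eta$ and spectral measure $\mu$. Assume that $p_k\leq\eta$ for all $k$, and that $P(y)=\sum_kp_kq_ky^{2k-1}$ converges on the support of $\mu$. Then thinning transforms the weights $\prod\omega(\cc)$ into weights $\prod\omega'(\cc)$, with $\omega'(\square)=(1-4p_2)\omega(\square)$ and $\omega'(\cc)\leq(3\eta)^{e(\cc)}$. The total weight of each $Q$ is unchanged. The spectral measure of $\omega'$ is the image of $\mu$ under $y\mapsto y-P(y)$.
\end{lemma}

\begin{proof}
Faces of components are rims of old cells, so each pick is made inside one new cell. Let $\omega'(\cc)$ be the total weight of the old dissections of $\cc$, together with picks, that delete exactly the glued pairs of $\cc$. This gives the product form. A given set $F$ of edges is picked with probability at most $(2\eta)^{|F|}$. Hence $\omega'(\cc)\leq\sum_F\eta^{e(\cc)-|F|}(2\eta)^{|F|}=(3\eta)^{e(\cc)}$.

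The new disc weight $W'_k$ is the weight of old discs, with picks, in which no edge of the root face is picked. We use inclusion--exclusion over the set $I$ of sides of the root face that are picked from behind. The faces behind these sides are distinct, since a face picks only once. Let their degrees be $2j_i$, $i\in I$. Removing the corresponding edges and the fillings of these faces leaves a disc of perimeter $2k+\sum(2j_i-2)$. Given $I$ and the $j_i$, this operation is reversible. Therefore
\[
W'_k=\sum_I(-1)^{|I|}\sum_{(j_i)}\Big(\prod_{i\in I}p_{j_i}q_{j_i}\Big)W_{k+\sum(j_i-1)}=\int(y-P(y))^{2k}\,d\mu(y),
\]
and the sums converge absolutely.
\end{proof}

\subsection{The transport map}

Let $\mu_0$ and $\mu_1$ be the spectral measures of the uniform and interacting models. Both are supported in $[-3,3]$.

\begin{lemma}\label{lem:transport}
Given $\eps>0$ and $L>3$, if the interaction is weak enough, there is an odd analytic function $T$ on $\{|y|\leq L\}$, real on the real axis, with $|T(y)-y|\leq\eps$ and $T_*\mu_1=\mu_0$.
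\end{lemma}

\begin{proof}
By Lemma~\ref{lem:crit}, $u'(r)=(R-r)v(r)$, where $R$ is close to $2$ and $v$ is analytic and close to $1/2$ on an arbitrarily large disc. The density of $\mu_1$ at $y$ is
\[
\int_{y^2/4}^R\frac{u'(r)\,dr}{\pi\sqrt{4r-y^2}}=\frac{(R-y^2/4)^{3/2}}{2\pi}\int_0^1\frac{1-s}{\sqrt s}\,v\big(y^2/4+s(R-y^2/4)\big)\,ds.
\]
Rescale both measures to $[-1,1]$. Their densities become $c_0(1-x^2)^{3/2}$ and $c_0(1-x^2)^{3/2}(1+\sigma(x))$. Here $\sigma$ is even, analytic and small on $|x|\leq L$, and $\int_0^1(1-x^2)^{3/2}\sigma=0$. Thus
\[
\psi(x)=(1-x^2)^{-5/2}\int_0^x(1-z^2)^{3/2}\sigma(z)\,dz
\]
is analytic near $[-1,1]$. It solves $(1-x^2)\psi'-5x\psi=\sigma$, so it extends to $|x|\leq L$. It is small on the circle $|x|=L$, and hence inside.

We look for the rescaled transport map in the form $x+(1-x^2)\tau(x)$. Equality of the distribution functions becomes
\[
\int_0^{\tau(x)}\big(1-2xs-(1-x^2)s^2\big)^{3/2}ds=\psi(x).
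\]
The left side is $\tau+O_L(\tau^2)$. So there is a unique small solution, and it is analytic, odd and real. Undoing the rescalings gives $T$.
\end{proof}

\subsection{Matching the face weights}

\begin{lemma}\label{lem:match}
For every small enough $a>0$ there is $\eta_0>0$ such that, for interactions of strength $\eta_0$, the following holds. Two successive thinnings turn the uniform and interacting models into weightings $\omega_0$ and $\omega_1$, of strength $117a$, that have the same sequence $q$. All pick probabilities are at most $13a$, and $q_k\geq a^k/2$.
\end{lemma}

\begin{proof}
First thin both models with $p_2=a/q_2\leq13a$ and $p_k=0$ for $k\neq2$. By Lemma~\ref{lem:thin}, the spectral measures are pushed forward by $\varphi(y)=y-ay^3$. Let $Y(x)=\sum_kY_kx^{2k-1}$ be the inverse series, so that $Y=x+aY^3$. For small $a$ it converges on $[-3,3]$ and inverts $\varphi$ there. We claim that in both models the new face weights satisfy
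\begin{equation}\label{eq:lower}
q'_k\geq ak\,Y_k\qquad(k\geq1).
\end{equation}
For $k=1$, glue two adjacent sides of a face of degree $4$ and let the face pick one of them. This gives fillings of perimeter $2$ of total weight $a$. For $k\geq2$, glue $k-1$ faces of degree $4$ in a tree. Let one of them pick nothing, and let each of the others pick the side leading to that one. The resulting fillings have total weight
\[
(q_2-4a)\,\frac{2k}{4}\,[x^{2k}]Y^4\ \geq\ (q_2-4a)\,\frac k2\,\frac{Y_k}{a},
\]
which proves \eqref{eq:lower}.

Now let $\chi(y)=\varphi(y)-a^2y$. We thin the two models a second time, with the series
\[
P_0(x)=a^2Y(x),\qquad P_1(x)=x-\chi\big(T(Y(x))\big)=a^2Y(x)+h(Y(x)),
\]
where $h=\chi-\chi\circ T$. Write $h(y)=\sum_jh_jy^{2j-1}$. Coefficient by coefficient, $Y^3\leq Y/a$, and hence $Y^{2j-1}\leq a^{1-j}Y$. Apply Lemma~\ref{lem:transport} with $L=2/\sqrt a$ and $\eps$ small. Cauchy's estimates give $\sum_j|h_j|a^{1-j}\leq a^2$. So the coefficients of $P_0$ and $P_1$ lie between $0$ and $2a^2Y_k$. By \eqref{eq:lower}, both series come from genuine pick probabilities $p_k\leq2a/k$. The bounds on the strength and on $\omega_\iota(\square)$ follow from Lemma~\ref{lem:thin}. The final face weights are at least $(1-4a)q'_k\geq a^k/2$.

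The final spectral measures are $\chi_*\mu_0$ and $(\chi\circ T)_*\mu_1$, which are equal. Call this measure $\mu$. It remains to see that $\mu$ determines $q$. Suppose that $q$ and $\tilde q$ both have disc weights $W_k=\int y^{2k}d\mu$. Tutte's equation
\[
W_k=\sum_jq_jW_{k+j-1}+\sum_{i+i'=k-1}W_iW_{i'}
\]
shows that the even function $\sum_j(q_j-\tilde q_j)y^{2j}\in L^1(\mu)$ is orthogonal to all polynomials. Since $\mu$ has a positive density on an interval around $0$, we get $q=\tilde q$.
\end{proof}

From now on $a$ is a small absolute constant, and $\eta_0$ is given by Lemma~\ref{lem:match}. We use \eqref{eq:small} for $\omega_0$ and $\omega_1$ with finitely many absolute values of $L$. The letters $q$, $W_k$ and $R$ refer to the common sequence. Thinning can only decrease the weight of discs, so Lemma~\ref{lem:crit}(a) holds for $\omega_0$ and $\omega_1$. In particular $4R\leq9$, by \eqref{eq:Wbounds}.

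\section{Coupling of the two models}\label{sec:coupling}

Throughout this section, $\iota\in\{0,1\}$.

\subsection{Sizes of cells and fillings}

\begin{lemma}\label{lem:peierls}
Fix a quadrangulation $Q$, possibly with an additional root face, and choose $D$ with probability proportional to $\prod\omega_\iota(\cc)$. Let $n\geq2$, and fix at most $n^{10}$ faces, say $\ell$ of them. With probability at least $1-n^{-20}$, the cells containing these faces satisfy
\[
\max|\cc|\leq K\log n,\qquad\sum|\cc|^2\leq K(\ell+\log^2n).
\]
The same holds in any finite or infinite quadrangulation if $D$ is produced by the two thinnings of the uniform model.
\end{lemma}

\begin{proof}
In both settings, prescribed distinct cells $\cc_1,\dots,\cc_m\neq\square$ all occur with probability at most $\prod\theta^{|\cc_i|}$, where $\theta=O(\sqrt a)$. In the first setting, compare with the configuration in which these cells are broken into squares. In the second, a given set $F$ of edges is deleted with probability at most $(52a)^{|F|}$.

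The dual graph has degree $4$, so at most $K_1^s$ possible cells of size $s$ contain a given face, with $K_1$ absolute. This gives the first bound. Let $z=1/(K\log n)$. For $s\leq K\log n$ we have $e^{zs^2}-1\leq zs^2e^s$. Expanding the product over cells,
\[
\E\exp\Big(z\sum_{|\cc|\leq K\log n}|\cc|^2\Big)\leq e^{z\ell}\Big(1+z\sum_{s\geq1}s^2(eK_1\theta)^s\Big)^\ell\leq e^{2z\ell}.
\]
Markov's inequality gives the second bound.
\end{proof}

Let $C$ be the skeleton, or the root component of a disc. Take a geodesic of $Q$ between two vertices of $C$. Whenever it leaves $C$, it makes an excursion into a filling, and we can follow the rim of that filling instead. Apply Lemma~\ref{lem:peierls} to the faces along one geodesic for each pair of vertices. If $Q$ has at most $n^2$ vertices, then with probability at least $1-n^{-10}$,
\begin{equation}\label{eq:bilip}
d_Q\leq d_C\leq K(d_Q+\log^2n)\quad\text{on }V(C).
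\end{equation}

Let $\xi^\iota_k$ be the size of a filling of perimeter $2k$ drawn with its normalized $\omega_\iota$-weight, and let $m^\iota_k=\E\xi^\iota_k$.

\begin{lemma}\label{lem:mean}
We have $m^\iota_k\leq Kk^{5/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:small} and Lemma~\ref{lem:crit}(a), $\sum_j9^jq_jm^\iota_j<\infty$. The sum of weight times size over discs of perimeter $2k$ is $\sum_jq_jm^\iota_j\,\partial W_k/\partial q_j$. So, by \eqref{eq:Wbounds}, such a disc has mean size at most $Kk^{5/2}$. Given that its root cell has size $s$, a filling thus has mean size at most $Ks^{5/2}$. The fillings whose root cell has size $s$ have total weight at most $2^{-s}$, while $q_k\geq a^k/2$. Hence the values $s>Kk$ contribute $O(1)$ to $m^\iota_k$.
\end{proof}

Put $\pi(0)=1/R$ and $\pi(k)=\binom{2k-1}{k}q_kR^{k-1}$ for $k\geq1$. This is a probability measure, because $u(R)=1$. It has exponential tails, by \eqref{eq:small}.

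\begin{lemma}\label{lem:lln}
Let $\phi$ have polynomial growth, with $\phi(0)=0$, and let $\eps>0$. Consider the maps of genus $g$ with $n$ edges such that
\[
\Big|\sum_f\phi(\deg(f)/2)-n\sum_k\pi(k)\phi(k)\Big|>\eps n.
\]
Their total $w_q$-weight decays faster than any power of $n$.
\end{lemma}

\begin{proof}
By \cite{BDG,Ch}, pointed maps of genus $g$ with $n$ edges are encoded by labelled mobiles. These are bicoloured one-face maps of genus $g$ with $n$ edges, with a black vertex of degree $k$ for each face of degree $2k$. The white vertices carry labels, defined up to a shift, that decrease by at most one from each neighbour of a black vertex to the next. Detaching $2g$ suitable edges from their white ends gives a labelled plane tree with the same black degrees. Each tree arises from polynomially many mobiles.

There are $n!/(n_0!\prod_{k\geq1}n_k!)$ rooted bicoloured plane trees with $n$ edges and $n_k$ black vertices of degree $k$, where $n_0=n+1-\sum_{k\geq1}n_k$. Each has $\prod\binom{2k-1}{k}^{n_k}$ labellings. Their total weight is thus $R/(n+1)$ times the probability that $n+1$ independent samples of $\pi$ take each value $k$ exactly $n_k$ times. Since $\phi$ has all moments under $\pi$, the result follows.
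\end{proof}

\subsection{Existence of the skeleton}

Fix $g\geq1$ and let $\alpha=\alpha_g=(5g-3)/2$. Let $M^g_\iota(n)$ be the total $\omega_\iota$-weight of dissected quadrangulations of genus $g$ and size at most $n$. By Theorem~\ref{th:known}, $M^g_0(n)$ is asymptotic to a constant times $n^\alpha$.

Define an infinite measure $\Lambda$ as follows. Take a map $C$ of genus $g$ with weight $w_q(C)$. Draw for each face an $\omega_0$-filling and an $\omega_1$-filling, independently and with their normalized weights. Let $E$ be the number of edges of $C$, and $S_\iota\geq E/2$ the total size of the $\omega_\iota$-fillings. Move the root to a uniform oriented edge of the filled quadrangulation. Then
\begin{equation}\label{eq:Lambda}
(2S_\iota/E)\,\Lambda\quad\text{gives the $\omega_\iota$-weight on dissected quadrangulations with a skeleton.}
\end{equation}

\begin{lemma}\label{lem:skeleton}
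We have $\Lambda[S_\iota/E;\,E\leq n]=O(n^\alpha)$ and $M^g_\iota(n)=O(n^\alpha)$. The dissected quadrangulations without a skeleton contribute $o(n^\alpha)$ to $M^g_\iota(n)$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:mean} and~\ref{lem:lln}, we have $\E[S_\iota\mid C]\leq KE$ except for a set of maps that contributes $O(1)$ to the quantities considered here. For the other maps, $S_0\leq2KE$ with probability at least $1/2$. So \eqref{eq:Lambda} gives $\Lambda(E\leq n)\leq2M^g_0(2Kn)+O(1)=O(n^\alpha)$, and the first bound follows. The second bound follows from the first and the last assertion, which we prove by induction on $g$.

Suppose there is no skeleton. By Euler's formula, there is a cell $\cc$ that has positive genus, or lies on a cycle of the incidence graph, or separates two components of positive genus. Removing $\cc$ leaves connected pieces of genera $h_i<g$, with $b_i\geq1$ holes. Put $g_i=h_i+b_i-1$. Then $g$ is the genus of $\cc$ plus $\sum g_i$. We bound the weight of unrooted configurations of size at most $n$ by summing over the rooted cell and then over the pieces. There are polynomially many choices in $|\cc|$ for the grouping of the rims and the genera.

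A piece with $g_i=0$ is a disc, and $W_k\leq9^k$. In any other piece, fill each hole of length $2k$ in a fixed way with at most $k$ cells $\square$, and remember one marked edge per hole. This costs a factor $20^k$ in weight, and the size stays below $3n$. If $h_i\geq1$, induction bounds the resulting weight by $O(n^{e_i})$, where
\[
e_i=\alpha_{h_i}+b_i-1=\alpha_{g_i}-\tfrac32(b_i-1).
\]
If $h_i=0$, Lemma~\ref{lem:crit}(a) with $k=1$ gives the exponent $e_i=b_i-2=g_i-1$. In all cases $e_i\leq\alpha_{g_i}$, and $e_i\leq\alpha_{g_i}-3/2$ if $b_i\geq2$ and $g_i\geq2$.

For $g\geq2$ we get $\sum e_i\leq\alpha_g-3/2$. Indeed, either two pieces have $g_i\geq1$, or $\cc$ has positive genus, or one piece has $g_i=g$ and $b_i\geq2$. For $g=1$ all exponents vanish. The sum over $\cc$ converges by \eqref{eq:small}. So the unrooted weight is $O(n^{\alpha-3/2})$ for $g\geq2$, and it is bounded in $n$ for $g=1$. Rooting multiplies the weight of a configuration by four times its size, which gives $o(n^\alpha)$ in both cases.
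\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:coupling}, item 1, and of Corollary~\ref{cor:count}]
Let $s_\iota=\sum_{k\geq1}\pi(k)m^\iota_k$ and $\kappa=s_0/s_1$. Fix $\eps>0$, and let $G$ be the event that $|S_0/E-s_0|+|S_1/E-s_1|>\eps$. We claim that for every $K$,
\begin{equation}\label{eq:G}
\Lambda[S_\iota/E;\ S_\iota\leq Kn,\ G]=o(n^\alpha).
\end{equation}
By Lemma~\ref{lem:skeleton}, the part $E\leq\eps'n$ contributes $O((\eps'n)^\alpha)$. On the rest, $S_\iota/E\leq K/\eps'$ and $E\leq2Kn$. Apply Lemma~\ref{lem:lln}, for both models, to $\phi(k)=\E\xi_k$ and to $\phi(k)=\E[\xi_k;\xi_k>L]$ with $L$ large. Outside a negligible set of maps $C$, the weak law of large numbers then shows that $G$ has arbitrarily small conditional probability. This proves \eqref{eq:G}.

The $\omega_0$-weight of the sizes in an interval of length $\eps n$ below $Kn$ is $O(\eps n^\alpha)$. So \eqref{eq:G} shows that the two measures
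\[
\frac{2S_1}{E}\mathbf 1_{n\leq S_1\leq\lambda n}\,\Lambda\qquad\text{and}\qquad\kappa^{-1}\frac{2S_0}{E}\mathbf 1_{\kappa n\leq S_0\leq\lambda\kappa n}\,\Lambda
\]
differ by $o(n^\alpha)$ in total variation. Their masses are of order $n^\alpha$. By \eqref{eq:Lambda} and Lemma~\ref{lem:skeleton}, we can therefore couple $Q^0$ and $Q^1$ so that w.h.p.\ they come from the same $C$ and the same two families of fillings. The faces of $C$ have degree $O(\log n)$ by Lemma~\ref{lem:peierls}.

The same comparison gives $M^g_1(n)\sim\kappa^{-1}M^g_0(\kappa n)\sim\kappa^{\alpha-1}M^g_0(n)$, which is Corollary~\ref{cor:count}.
\end{proof}

\subsection{Heights of the fillings}

The \emph{height} of a disc or a filling is the largest distance from one of its vertices to its root face or root rim. Let $\mathsf h_k$ and $\tilde{\mathsf h}_k$ be the sums of $\omega_\iota$-weight times height${}^5$ over discs and over fillings of perimeter $2k$.

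\begin{lemma}\label{lem:height}
We have $\sum_k20^k\tilde{\mathsf h}_k<\infty$.
\end{lemma}

\begin{proof}
Let $\Delta_k=\sum w_q(M)\diam(M)^5$, the sum being over planar maps with a root face of degree $2k$. We may view $M$ as the root component of an $\omega_0$-disc $Q$. The dissections of a given $Q$ have total weight at most $12^{-|Q|}$. By \eqref{eq:bilip},
\[
\Delta_k\leq K\sum_Q12^{-|Q|}\big(\diam Q+\log^2(|Q|+k+2)\big)^5.
\]
Close $Q$ with at most $k$ squares, which decreases its diameter by at most $k$. The diameter of a uniform planar quadrangulation with $n$ faces has fifth moment $O(n^{5/4})$ \cite{CS}, and $\sum n^{-5/2+5/4}<\infty$. Hence $\Delta_k\leq K13^k$.

The height of a disc is at most the diameter of its root component plus the largest height of a filling. So \eqref{eq:Wbounds} gives
\[
\mathsf h_k\leq16\Delta_k+16\sum_j9^{k+j}\tilde{\mathsf h}_j.
\]
The filling $\square$ has height $0$. A filling with another root cell $\cc$ has height at most $2|\cc|$ plus the largest height of its discs. Put $\mathsf h^*=\sup_k\mathsf h_k/13^k$. By \eqref{eq:small}, $\sum_j20^j\tilde{\mathsf h}_j\leq(1+\mathsf h^*)/32$. Thus $\mathsf h^*\leq K+\mathsf h^*/2$. Applying these inequalities inductively to discs of bounded nesting depth shows that $\mathsf h^*<\infty$.
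\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:coupling}, item 2]
Consider the unrooted configurations of size at most $Kn$ in which some face of the skeleton has a filling of height more than $\eps n^{1/4}$. Replace that filling by at most $k$ cells $\square$, where $2k$ is its perimeter, and put the root there. Their weight is therefore at most
\[
\eps^{-5}n^{-5/4}\sum_k20^k\tilde{\mathsf h}_k\;M^g_\iota(3Kn)=O(n^{\alpha-5/4}).
\]
Their rooted weight is $O(n^{\alpha-1/4})=o(n^\alpha)$.
\end{proof}

\section{Distances in the half-plane}\label{sec:half}

\subsection{A local metric}

We now express the distance of $Q^1$ as a passage time on $Q^0$. In any finite or infinite quadrangulation, attach independent uniform \emph{marks} to the sides of the faces. Use them to perform the two thinnings of the uniform model, and to draw an $\omega_1$-filling for each rim of each resulting cell. Each rim uses only the marks on its own sides. Define a graph with the following \emph{$\delta$-edges}:
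\begin{itemize}
\item each undeleted edge, with length $1$;
\item each deleted edge, with length $2|\cc|$, where $\cc$ is its cell;
\item a chord between any two corners of a rim, whose length is their distance in the filling drawn for that rim.
\end{itemize}
Let $\delta$ be the resulting metric and $d$ the graph distance.

A chord of $\cc$ has length at most $2|\cc|$, and its ends are at $d$-distance at most $2|\cc|$. If there is a skeleton, an excursion away from it can therefore be replaced by a chord. So $\delta$-geodesics between vertices of the skeleton can be chosen to visit only such vertices, and we always choose them so. On the skeleton, $\delta$ is the distance of the quadrangulation obtained by inserting the $\omega_1$-fillings. Also, by Lemma~\ref{lem:peierls}, for any given $x,y$ with $d(x,y)\leq n^9$ and $n$ large, with probability at least $1-n^{-20}$,
\begin{equation}\label{eq:up}
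\delta(x,y)\leq K\big(d(x,y)+\log^2n\big).
\end{equation}

A $\delta$-edge or $\delta$-path is \emph{visible} in a set of faces if it is present, with the same length, in every marked quadrangulation that contains these faces with the same marks and gluings. If a cell and the cells adjacent to it have size at most $s$, then its $\delta$-edges are visible in the faces within dual distance $O(s)$ of it.

\subsection{Labelled forests and the constant $c$}

Let $(T_i)_{i\in\mathbb Z}$ be independent critical geometric Galton--Watson trees. Label the roots $0$, and let the label increments along edges be independent and uniform in $\{-1,0,1\}$. The probability that $T_0$ reaches the label $-j$ is $2/((j+1)(j+2))$ \cite{BDG2}. List the corners from left to right. Join each corner to its \emph{successor}, the first later corner whose label is smaller by one. As in \cite{CS}, this gives a quadrangulation $H_0$ of the half-plane, with one face per tree edge. We mark its faces. Chains of successors are geodesics. The chain from the first corner of $x$ is denoted by $(\gamma^x(i))_{i\geq0}$, and we omit integer parts.

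For $j\geq0$, the \emph{gates of line $j$} are the vertices labelled $-j$ whose strict ancestors have larger labels. There is one per tree on average. Index them from left to right, giving index $0$ to the first one in $T_0,T_1,\dots$ The subtrees rooted at these gates form a copy of the forest, independent of the part above them. Labels change by at most one along the contour. So these subtrees define a submap $H_j$, and every path that leaves $H_j$ does so through a gate. The chain $\gamma$ from the root of $T_0$ passes through the gate of index $0$ of each line.

The marked layers between consecutive lines are independent and identically distributed. Add independent layers for $j<0$. We obtain an infinite quadrangulation, which we call the \emph{extension} of $H_0$ around the root of $T_0$. It is locally finite, since the ball of radius $j-1$ around $\gamma(0)$ lies in $H_{-j}$. Seen from $\gamma(j)$, it is stationary and ergodic in $j$. Moreover $\delta(\gamma(0),\gamma(1))$ is integrable. By Kingman's theorem there is a constant $c\geq0$ such that, in the extension,
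\begin{equation}\label{eq:kingman}
\delta(\gamma(0),\gamma(j))/j\longrightarrow c\quad\text{almost surely and in }L^1.
\end{equation}

We need a simple coalescence property. Fix $A,\eps>0$, and call a tree \emph{deep} if it reaches the label $-\eps h$. Call \emph{reference gates} the roots whose index is a multiple of $\eps'h^2$. They cut the indices $|i|\leq Ah^2$ into sectors. The probability that some sector contains two deep trees is $O(A\eps'/\eps^4)$. Outside this event, for each such root $x$,
\begin{equation}\label{eq:ref}
\gamma^x(\eps h)=\gamma^{x'}(\eps h)\quad\text{for one of the two reference gates $x'$ bounding its sector.}
\end{equation}
Indeed, two chains have merged at depth $\eps h$ if there is no deep tree between their starting corners.

\begin{lemma}\label{lem:half}
There is a constant $K_*$ such that, for all $A\geq1$ and $\eps\in(0,1)$, the following holds w.h.p.\ as $h\to\infty$. Let $\mathcal T$ be the set of trees of index $|i|\leq Ah^2$.
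\begin{enumerate}
\item[(U)] For every root $x$ in $\mathcal T$ and every $\ell\in[h,Ah]$, there is a $\delta$-path from $\gamma^x(\eps h)$ to $\gamma^x(\ell)$ of length at most $c\ell+\eps h$. It is visible in the faces within distance $\log^2h$ of this part of $\gamma^x$.
\item[(L)] Let $v,w$ be vertices of $\mathcal T$. Assume that $v$ is within distance $\eps h$ of a root in $\mathcal T$, and $w$ is within distance $\eps h$ of a gate of line $h$ in $\mathcal T$. Then every $\delta$-path from $v$ to $w$ that is visible in $H_0$ has length at least $(c-K_*\eps)h$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:ref} with $\eps'$ small, it suffices to prove (U) for boundedly many reference gates, and hence for $\gamma$. Let $\eps_1=\eps/4A$. Choose $m$ with $\E\,\delta(\gamma(0),\gamma(m))<(c+\eps_1)m$. Let $X_\varrho$ be the least length of a $\delta$-path from $\gamma(0)$ to $\gamma(m)$ that either follows $\gamma$ or is visible in the ball of radius $\varrho$ around $\gamma(0)$. By dominated convergence, $\E X_\varrho<(c+\eps_1)m$ for large $\varrho$. Concatenate the shifts of these paths and apply the ergodic theorem. By Lemma~\ref{lem:peierls}, w.h.p.\ the first $Ah$ edges of $\gamma$ have length $O(\log h)$ and are visible within distance $O(\log h)$. This handles the incomplete blocks at the two ends and gives (U).

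For (L), fix a large $A'$. With probability close to $1$, no tree of $\mathcal T$ reaches the label $-A'h$, the gates of line $h$ in $\mathcal T$ have index at most $A'h^2$ in absolute value, and $\mathcal T$ has at most $h^5$ vertices. We may also assume \eqref{eq:ref}, and (U) in $H_h$ with parameter $A'$.

For each reference gate $x'$, build an extension of $H_0$ around $x'$. W.h.p., in each of them, \eqref{eq:kingman} gives
\[
\delta\big(\gamma^{x'}(\eps h),\gamma^{x'}(A'h)\big)\geq c(A'-\eps)h-o(h).
\]
W.h.p., \eqref{eq:up} with $n=h$ also holds in each of them for all pairs among the vertices of $\mathcal T$ and the first $\eps h$ vertices of the chains from gates of lines $0$ and $h$ in $\mathcal T$.

Let $x$ and $y$ be the gates close to $v$ and $w$, and work in the extension around the gate $x'$ of \eqref{eq:ref}. The chains from $x$ and $y$ meet at $z=\gamma^{x'}(A'h)=\gamma^y(A'h-h)$. Go from $\gamma^x(\eps h)$ to $v$, follow the given path to $w$, go to $\gamma^y(\eps h)$, and follow the path of (U) to $z$. The two visible paths are $\delta$-paths of the extension. If the given path has length $X$, we get
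\[
c(A'-\eps)h-o(h)\leq2K\eps h+X+2K\eps h+c(A'-1)h+\eps h.
\]
This is (L).
\end{proof}

\section{Convergence of weakly interacting quadrangulations}\label{sec:proof}

Let $Q=Q^0$, with marks, and let $d=d_Q$. By Section~\ref{sec:coupling}, we may assume that w.h.p.\ $Q$ has a skeleton $C$ on which $\delta=d_{Q^1}$. We use Lemma~\ref{lem:peierls} and \eqref{eq:up} in $Q^0$, and \eqref{eq:bilip} in $Q^1$. W.h.p.\ all cells have size $O(\log n)$, and
\begin{equation}\label{eq:both}
\delta\leq K(d+\log^2n)\ \text{ on }V(Q),\qquad d\leq d_C\leq K(\delta+\log^2n)\ \text{ on }V(C).
\end{equation}

Let $\mathcal N(s,r)$ be the event that no set of vertices of diameter at most $rn^{1/4}$ separates two vertices that are both at distance at least $sn^{1/4}$ from it. For each $s>0$, its probability tends to $1$ as $n\to\infty$ and then $r\to0$. This follows from Theorem~\ref{th:known}: a surface minus a point is path-connected, and a path in the limit can be followed by a path in $Q$.

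\subsection{Gates in genus $g$}

Let $\rho$ be a uniform vertex of $Q$. The bijection of \cite{CMS} encodes $(Q,\rho)$ by a labelled one-face map of genus $g$, not necessarily bipartite. Its labels are the distances to $\rho$, up to a shift. The edges of $Q$ join corners to their successors in the cyclic order, and corners of minimal label to $\rho$. The \emph{core} of the one-face map is what remains after repeatedly removing leaves. Shift the labels so that their minimum on the core is $0$, and let $-J$ be the label of $\rho$.

As in \cite{Gu}, $Q$ has a non-contractible closed walk of length $2J$. To see this, take a core vertex labelled $0$, a core edge $e$ at this vertex, and the chains from the two corners adjacent to $e$. They form a loop homotopic to the dual loop of $e$. Either this loop crosses a cycle once, or it has cycles of the one-face map on both sides. In both cases it is non-contractible. So by Theorem~\ref{th:known},
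\begin{equation}\label{eq:J}
\min_\rho J\geq s_0n^{1/4}\quad\text{with probability tending to $1$ as $n\to\infty$ and then $s_0\to0$.}
\end{equation}

For $1\leq j<J$, define the gates of line $j$ as before, ancestors being taken towards the core. The $N$ subtrees rooted at these gates are cyclically ordered. Together with $\rho$ they define a submap $H_j$ of $Q$. The gates are at distance $J-j$ from $\rho$, and they separate $H_j$ from the core. The \emph{upper part} is the one-face map without the strict descendants of the gates.

\begin{lemma}\label{lem:transfer}
Let $j=j(n)\geq1$. Then $N/\sqrt n$ is tight. Suppose that, for every upper part with $N\leq A\sqrt n$, an event has probability at most $p$ when the subtrees are independent copies of $T_0$. Then it occurs in $Q$, together with $N\leq A\sqrt n$, with probability at most $K_Ap$.
\end{lemma}

\begin{proof}
Give each unrooted labelled one-face map with $m$ edges the mass $12^{-m}/|\mathrm{Aut}|$. Those with at most $m$ edges have mass $O(m^\alpha)$. The law of $(Q,\rho)$ is at most $Kn^{-\alpha}$ times this measure, restricted to at most $Kn$ edges. A labelled tree with $m$ edges has probability $12^{-m}/2$. So under the unrestricted measure, given the upper part, the subtrees are independent copies of $T_0$.

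The total size of $N\leq2A\sqrt n$ such trees is at most $A^2n$ with probability bounded below. For $A\geq1$, the configurations with an upper part of size at most $Kn$ and $N\leq2A\sqrt n$ thus have mass $O((A^2n)^\alpha)$. This proves the second assertion. If $N\geq A\sqrt n$, the subtrees have total size at most $Kn$ with probability at most $e^{-A/K'}$, for some constant $K'$. Summing over dyadic values of $A$ gives tightness.
\end{proof}

\begin{lemma}\label{lem:slab}
There are constants $K_2,K_3$ with the following property. Fix $\eps\in(0,1/3)$ and $0<\zeta<s$, and let $h=\lfloor\zeta n^{1/4}\rfloor$. On $\mathcal N(s,K_2\zeta)$, except with probability $o(1)$, the following holds for all multiples $j$ of $h$ with $sn^{1/4}\leq j\leq J-sn^{1/4}$.
\begin{enumerate}
\item[(U$'$)] Every gate $x$ of line $j$ satisfies $\delta(x,\gamma^x(h))\leq(c+K_3\eps)h$.
\item[(L$'$)] Every $\delta$-geodesic between vertices of $C$ that goes from outside $H_j$ to $H_{j+h}$ has a portion of length at least $(c-K_3\eps)h$. The portions for different values of $j$ are disjoint.
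\end{enumerate}
\end{lemma}

\begin{proof}
Since $J/n^{1/4}$ is tight, it suffices to treat one value of $j$. By Lemma~\ref{lem:transfer} we may assume that $N\leq Ah^2$. Number the gates cyclically, and take as reference gates those whose index is a multiple of $\eps'h^2$. Their number is bounded. The chain from a reference gate to $\rho$ is called a \emph{seam}. If $\eps'$ is small, the argument for \eqref{eq:ref} shows that, with probability close to $1$, every gate is within distance $h$ of a reference gate.

Cut the cyclic sequence of subtrees just before a reference gate. Complete it with independent trees to a forest indexed by $\mathbb Z$. The only successors that change are those that wrap around the cut, and in $Q$ they lie on the seam. So the part of $H_j$ at distance more than $2$ from the seam is the same in $Q$ and in this half-plane. By Lemma~\ref{lem:transfer}, w.h.p.\ the conclusions of Lemma~\ref{lem:half} hold in all these half-planes.

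By \eqref{eq:both}, there is a constant $K_4\geq3$ such that a $\delta$-path of length at most $ch$ through vertices of $C$ has diameter at most $(K_4-2)h$. We claim that for each gate $x$, the ball $B(x,K_4h)$ misses some seam. Otherwise, since labels decrease by one at each step of a seam, all reference gates are within $2K_4h$ of $x$. The set of gates then has diameter at most $(4K_4+2)h$. But it separates $\rho$ from the core, and both are at distance at least $sn^{1/4}$ from it. This contradicts $\mathcal N(s,K_2\zeta)$ for $K_2=4K_4+2$.

Assertion (U$'$) now follows from (U) in the half-plane of a seam missed by $B(x,K_4h)$, and from \eqref{eq:both} for the first $\eps h$ steps.

For (L$'$), start the portion just after the last time that the geodesic is within distance $\eps h/2$ of the gates of line $j$ or of the complement of $H_j$. End it at the first later time that it is within $K\log n$ of a gate of line $j+h$. This time exists because each $\delta$-edge spans a distance $O(\log n)$. The portions for different lines are disjoint. The portion starts within distance $\eps h$ of a gate $x$ of line $j$. If its length is at least $ch$, there is nothing to prove. Otherwise it stays in $B(x,(K_4-1)h)$, at distance more than $\eps h/2$ from the gates of line $j$. As cells have size $O(\log n)$, it is then visible in the half-plane of a seam missed by $B(x,K_4h)$, and (L) applies.
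\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{th:coupling}, item 3]
We measure $d$, $\delta$, $h$ and labels in units of $n^{1/4}$. Fix a small $\eps>0$. Each of the following choices can be made so that the corresponding event has probability at least $1-\eps$ for large $n$.
\begin{itemize}
\item Choose $s_0$ as in \eqref{eq:J}.
\item Choose $r\leq\min(\eps,s_0/4)$ such that $\mathcal N(\min(\eps,s_0/2),3r)$ holds. Put $s=\eps r$.
\item Choose a fixed number of independent uniform vertices that form an $s$-net of $Q$. This is possible because the limit measure has full support.
\item Choose $\zeta<s$ such that $\mathcal N(s,K_2\zeta)$ holds, and apply Lemma~\ref{lem:slab} to each vertex of the net.
\end{itemize}
For a vertex $\rho$ of the net, let $j$ be the multiple of $h$ with $r\leq J-j<r+h$, and put $H(\rho)=H_j$. The gates of line $j$ have diameter at most $3r$, and they separate $H(\rho)$ from the core, which is at distance at least $s_0/2$ from them. So $H(\rho)$ has diameter $O(\eps)$.

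Let $z$ be within distance $s$ of $\rho$. Apply Lemma~\ref{lem:slab} to the lines $j,j+h,\dots$, down to a distance between $2s$ and $3s$ from $\rho$. Summing, and using \eqref{eq:both} near $\rho$, we obtain two facts.
\begin{enumerate}
\item[(i)] Every gate $z'$ of line $j$ satisfies $\delta(z,z')\leq(c+O(\eps))r$ and $d(z,z')\geq(1-\eps)r$.
\item[(ii)] Let $z\in V(C)$, and let $z'$ be the first vertex outside $H(\rho)$ on a $\delta$-geodesic from $z$ to a vertex of $C$. Then $\delta(z,z')\geq(c-O(\eps))r$ and $d(z,z')\leq(1+O(\eps))r$.
\end{enumerate}

Now let $x,y\in V(C)$. Follow a $d$-geodesic from $z_0=x$ to $y$. Given $z_i$, choose a vertex $\rho$ of the net within distance $s$ of $z_i$. If $y\in H(\rho)$, stop. Otherwise let $z_{i+1}$ be the next gate of $H(\rho)$ on the geodesic. By (i), and by \eqref{eq:both} for the last piece,
\[
\delta(x,y)\leq(c+O(\eps))\,d(x,y)+O(\eps).
\]
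Do the same along a $\delta$-geodesic, taking for $z_{i+1}$ the next vertex outside $H(\rho)$. If this stops after $m$ steps, then (ii) gives $\delta(x,y)\geq m(c-O(\eps))r$ and $d(x,y)\leq m(1+O(\eps))r+O(\eps)$. Hence
\[
\delta(x,y)\geq(c-O(\eps))\,d(x,y)-O(\eps).
\]
The diameter of $Q$ is tight and $\eps$ is arbitrary, so item 3 follows.

Finally, by item 2 and Theorem~\ref{th:known}, the $d$-diameter of $V(C)$ is of order $n^{1/4}$. So the second bound in \eqref{eq:both} forces $c>0$. The constants $c$ and $\kappa$ were defined without reference to $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Theorem~\ref{th:coupling}, the Gromov--Hausdorff distance between $(V(Q^1),d_{Q^1})$ and $(V(Q^0),c\,d_{Q^0})$ is $o(n^{1/4})$ in probability, and $|Q^0|/|Q^1|\to\kappa$. Given its size, $Q^0$ is uniform. So Theorem~\ref{th:known} gives
\[
\big(V(Q^1),|Q^1|^{-1/4}d_{Q^1}\big)\longrightarrow b\,\mathbf S_g,\qquad b=c\,(8\kappa/9)^{1/4}.
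\]
This is the last assertion of the theorem.

By Corollary~\ref{cor:count}, the critical weight of the sizes up to $n$ is asymptotic to a constant times $n^\alpha$. Hence $Q_t$ is well defined for $t<t_c$, and $(1-t/t_c)|Q_t|$ converges to the Gamma law of shape $\alpha$. Condition this variable to lie in $[x,\lambda x]$, and put $n=x/(1-t/t_c)$. The conditional law of $Q_t$ has a density with respect to the law of $Q^1$ that lies between $e^{-(\lambda-1)x}-o(1)$ and $e^{(\lambda-1)x}+o(1)$. Covering $(0,\infty)$ by such intervals and letting $\lambda\downarrow1$ gives the joint convergence.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABA} L.~Addario-Berry and M.~Albenque, The scaling limit of random simple triangulations and random simple quadrangulations, \emph{Ann. Probab.} 45 (2017).
\bibitem{AMS} M.~Albenque, L.~M\'enard and G.~Schaeffer, Local convergence of large random triangulations coupled with an Ising model, \emph{Trans. Amer. Math. Soc.} 374 (2021).
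\bibitem{BHL} V.~Beffara, C.~B.~Huynh and B.~L\'ev\^eque, Scaling limits for random triangulations on the torus, arXiv:1905.01873.
\bibitem{BFG} F.~Bekerman, A.~Figalli and A.~Guionnet, Transport maps for $\beta$-matrix models and universality, \emph{Comm. Math. Phys.} 338 (2015).
\bibitem{BC} E.~A.~Bender and E.~R.~Canfield, The asymptotic number of rooted maps on a surface, \emph{J. Combin. Theory Ser. A} 43 (1986).
\bibitem{BCM} O.~Bernardi, N.~Curien and G.~Miermont, A Boltzmann approach to percolation on random triangulations, \emph{Canad. J. Math.} 71 (2019).
\bibitem{Be10} J.~Bettinelli, Scaling limits for random quadrangulations of positive genus, \emph{Electron. J. Probab.} 15 (2010).
\bibitem{Be12} J.~Bettinelli, The topology of scaling limits of positive genus random quadrangulations, \emph{Ann. Probab.} 40 (2012).
\bibitem{BM} J.~Bettinelli and G.~Miermont, Compact Brownian surfaces II. Orientable surfaces, preprint (2022).
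\bibitem{Bo} G.~Borot, Formal multidimensional integrals, stuffed maps, and topological recursion, \emph{Ann. Inst. Henri Poincar\'e D} 1 (2014).
\bibitem{BDG2} J.~Bouttier, P.~Di Francesco and E.~Guitter, Geodesic distance in planar graphs, \emph{Nuclear Phys. B} 663 (2003).
\bibitem{BDG} J.~Bouttier, P.~Di Francesco and E.~Guitter, Planar maps as labeled mobiles, \emph{Electron. J. Combin.} 11 (2004).
\bibitem{Ch} G.~Chapuy, Asymptotic enumeration of constellations and related families of maps on orientable surfaces, \emph{Combin. Probab. Comput.} 18 (2009).
\bibitem{CMS} G.~Chapuy, M.~Marcus and G.~Schaeffer, A bijection for rooted maps on orientable surfaces, \emph{SIAM J. Discrete Math.} 23 (2009).
\bibitem{CS} P.~Chassaing and G.~Schaeffer, Random planar lattices and integrated superBrownian excursion, \emph{Probab. Theory Related Fields} 128 (2004).
\bibitem{Cu} N.~Curien, \emph{Peeling random planar maps}, Lecture Notes in Math. 2335, Springer, 2023.
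\bibitem{CLG} N.~Curien and J.-F.~Le Gall, First-passage percolation and local modifications of distances in random triangulations, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52 (2019).
\bibitem{GS} A.~Guionnet and D.~Shlyakhtenko, Free monotone transport, \emph{Invent. Math.} 197 (2014).
\bibitem{Gu} E.~Guitter, Distance statistics in large toroidal maps, arXiv:1003.0372.
\bibitem{Ka} V.~A.~Kazakov, Ising model on a dynamical planar random lattice: exact solution, \emph{Phys. Lett. A} 119 (1986).
\bibitem{Kr} M.~Krikun, Local structure of random quadrangulations, arXiv:math/0512304.
\bibitem{LG} J.-F.~Le Gall, Uniqueness and universality of the Brownian map, \emph{Ann. Probab.} 41 (2013).
\bibitem{Le} T.~Leh\'ericy, First-passage percolation in random planar maps and Tutte's bijection, arXiv:1906.10079.
\bibitem{Mi} G.~Miermont, The Brownian map is the scaling limit of uniform random plane quadrangulations, \emph{Acta Math.} 210 (2013).
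\bibitem{Sh} M.~Shcherbina, Change of variables as a method to study general $\beta$-models: bulk universality, \emph{J. Math. Phys.} 55 (2014).
\bibitem{St} B.~Stufler, Non-bijective scaling limits and phase transitions of planar maps, arXiv:2608.21063.
\end{thebibliography}

\end{document}
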